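\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{On the Fermat equation over totally real cubic and quartic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fermat equation, totally real fields, auxiliary primes, Artin representations, Type II sums.}
\subjclass[2020]{11D41; 11N13; 11F30}

\begin{abstract}
We prove that Fermat's Last Theorem holds for almost all prime exponents over every totally real field $K$ of degree at most four. More precisely, for every fixed $A>0$,
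\[
\#\{p\leq X:\ x_1^p+x_2^p+x_3^p=0\text{ is soluble in }K^\times\}\ll_{K,A}X(\log X)^{-A}.
\]
The result extends to equations with coefficients and to two families of fields of unbounded degree.
\end{abstract}
\maketitle

\section{Introduction}

Over a fixed number field, a Diophantine equation with large exponents is expected to have only its obvious solutions. The basic example is
\begin{equation}\label{eq:fermat}
c_1x_1^p+c_2x_2^p+c_3x_3^p=0,\qquad x_1,x_2,x_3\in K^\times,
\end{equation}
where $K$ is a number field, $c_1,c_2,c_3\in K^\times$ are fixed and $p$ is a prime. When $c_1=c_2=c_3=1$ and $K$ contains no primitive cube root of unity, the asymptotic Fermat conjecture predicts that \eqref{eq:fermat} is soluble for only finitely many $p$; see Freitas--Kraus--Siksek \cite{FKS}.

For $K=\Q$, the oldest general approach is that of Sophie Germain. If $\ell=np+1$ is prime, the nonzero $p$th powers modulo $\ell$ are the $n$th roots of unity. Hence $\ell$ divides one of the unknowns unless it divides a resultant $W_n$, introduced by Wendt \cite{Wendt}. In 1985, Adleman--Heath-Brown \cite{AHB} and Fouvry \cite{Fouvry} combined a count of such exceptional primes with estimates for the largest prime factor of $\ell-1$. They obtained the first case of Fermat's Last Theorem for infinitely many $p$. Ten years later, Wiles \cite{Wiles} proved the full theorem by the modular method.

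Jarvis--Meekin \cite{JM} carried this method to $\Q(\sqrt2)$. Freitas--Siksek \cite{FS} gave a criterion for totally real fields in terms of an $S$-unit equation, and deduced the conjecture for five-sixths of real quadratic fields. This proportion has recently been raised to one \cite{RQ}. For fields of higher degree in which $2$ is totally ramified, see \cite{FKS,Kraus2}. For equations with coefficients, see \cite{Deconinck,HK}.

These results impose arithmetic conditions on the field. When the conditions fail, one may ask for a large set of exponents instead. Chen--Efemwonkieke--Sun \cite{CES} treated certain classes of $p$ modulo $48$ over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$. Kraus \cite{Kraus} combined the modular method with auxiliary primes, and so verified Fermat's Last Theorem over $\Q(\sqrt5)$ for $5\leq p<10^7$.

Small auxiliary primes have only now become available. OpenAI \cite{OpenAI} proved the Poisson--Dirichlet law for $\ell-1$ by means of a new Type II estimate, which was developed further in \cite{LWW,HLWW,Hughes}. In particular, Hughes \cite[Theorem~12 and Corollary~13]{Hughes} showed that almost every $q$ has a prime $\ell\equiv1\pmod q$ with $\ell\leq q^{1+o(1)}$. Over $K$, however, the auxiliary prime must have a prime ideal factor of degree one. For a quartic field with group $S_4$, no congruence condition on $\ell$ ensures this.

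In this paper, we obtain a set of exponents of density one over every totally real field of degree at most four, with no condition on its units, class group or ramification.

\begin{theorem}\label{thm:main}
Let $K$ be a totally real number field satisfying one of the following conditions:
\begin{enumerate}
\item[(i)] $[K:\Q]\leq4$;
\item[(ii)] $K$ is contained in an abelian extension of a quadratic field;
\item[(iii)] $[K:\Q]$ is prime and the Galois closure of $K$ is solvable over $\Q$.
\end{enumerate}
Let $c_1,c_2,c_3\in K^\times$ satisfy $c_1\pm c_2\pm c_3\neq0$ for all choices of signs. Then, for every fixed $A>0$, the number of primes $p\leq X$ for which \eqref{eq:fermat} has a solution is $O(X(\log X)^{-A})$.
\end{theorem}

The condition on the coefficients is necessary, since otherwise there is a solution in $\{\pm1\}^3$ for every odd $p$. We do not prove that the exceptional set is finite, and the implied constant is ineffective.

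The auxiliary primes come from the following result, whose new content is the non-abelian case.

\begin{theorem}\label{thm:primes}
Let $\Omega/\Q$ be a finite Galois extension whose group $G$ has an abelian subgroup of index at most two. Fix $\sigma\in G$ and $A>0$. For all but $O(X(\log X)^{-A})$ integers $q\leq X$ coprime to $2\operatorname{disc}\Omega$, there is a prime $\ell$ whose Frobenius class in $G$ contains $\sigma$ and which satisfies
\[
\ell\equiv1\pmod q,\qquad \ell\leq q\exp\big((\log q)^{1/5}\big).
\]
\end{theorem}

Two inputs are taken from recent preprints: the minor-arc estimate of \cite{OpenAI}, stated below as Lemma~\ref{lem:minor}, and a bound for sifted M\"obius sums from \cite{LWW}. The two-dimensional representations of $G$ also require a Type I estimate, which we deduce from a shifted convolution bound of Harcos \cite{Harcos}.

\subsection*{Notation}
The letters $p$ and $\ell$ denote primes. We write $\tau(n)$ for the number of divisors of $n$ and $\omega(n)$ for the number of its distinct prime factors. Its smallest and largest prime factors are $P^-(n)$ and $P^+(n)$, with $P^-(1)=\infty$ and $P^+(1)=1$. We put $e(t)=\exp(2\pi it)$,
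\[
R_y(n)=\one_{P^-(n)>y},\qquad V(y)=\prod_{p\leq y}(1-p^{-1}),
\]
and call $n$ $y$-sifted if $R_y(n)=1$. In Sections~\ref{sec:weights}--\ref{sec:primes}, the parameter $x$ is large and
\[
L=\log x,\qquad z=\exp(L^{0.01}),\qquad Z=\exp(L^{0.24}),\qquad U=x^{1/100}.
\]
Implied constants may depend on all data that are fixed independently of $x$.

\section{Auxiliary weights and Artin coefficients}\label{sec:weights}

\subsection{Auxiliary weights}
We use the prime sets of \cite[Section~3]{OpenAI}. Fix an integer $J\geq2$ and exponents $1/10<\vartheta_1<\cdots<\vartheta_J<1/5$, and put
\[
\mathcal P_i=\{p:\exp(L^{\vartheta_i})\leq p\leq\exp(2L^{\vartheta_i})\}.
\]
Let $\mathcal A$ be the set of products $p_1\cdots p_J$ with $p_i\in\mathcal P_i$. Let $Y$ be the power of two determined by
\begin{equation}\label{eq:Y}
Y\leq\exp\big(\tfrac32L^{\vartheta_J}\big)<2Y.
\end{equation}
We fix a smooth function $0\leq\eta\leq1$ supported in $[1,4]$, with $\eta\geq1/2$ on $[2,3]$ and $\sum_{j\in\mathbb Z}\eta(2^jt)=1$ for $t>0$. We set $w(a)=\eta(a/Y)\one_{a\in\mathcal A}$. On finitely supported arithmetic functions, we define a seminorm by
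\begin{equation}\label{eq:norm}
\|f\|^2=\frac1{xY}\sum_{h\geq1}\Big|\sum_aw(a)f(ah+1)\Big|^2.
\end{equation}
A bounded function supported on $n\ll x$ has seminorm $O(1)$.

\begin{lemma}\label{lem:trivial}
Let $k$ be fixed. Suppose that $f$ is supported on $n\ll x$ and that $|f(n)|\leq(L\tau(n))^k$.
\begin{enumerate}
\item[(i)] If the support of $f$ has at most $\Delta x$ elements, then $\|f\|\ll\Delta^{1/4}L^{k'}$, where $k'$ depends only on $k$.
\item[(ii)] For every fixed $A>0$,
\[
\|f\|^2=\frac1{xY}\sum_{(a,b)=1}w(a)w(b)\sum_{h\geq1}f(ah+1)\overline{f(bh+1)}+O(L^{-A}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Two applications of the Cauchy--Schwarz inequality give
\[
x\|f\|^2\leq4\sum_{n\geq2}|f(n)|^2\tau(n-1)
\leq4(\Delta x)^{1/2}\Big(\sum_{n\geq2}|f(n)|^4\tau(n-1)^2\Big)^{1/2}.
\]
The last sum is $\ll xL^{O_k(1)}$ by the usual divisor moments. This proves (i).

For (ii), the number of pairs in the support of $w$ with $(a,b)>1$ is at most
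\[
\sum_{p\geq\exp(L^{1/10})}(4Y/p)^2\ll Y^2\exp(-L^{1/10}).
\]
For each such pair, the sum over $h$ is $\ll(x/Y)L^{O_k(1)}$, by the Cauchy--Schwarz inequality and Shiu's bound \cite{Shiu} for $\tau^{2k}$ in progressions.
\end{proof}

We shall also use the estimate
\begin{equation}\label{eq:rankin}
\sum_{\substack{n>U^{1/2}\\P^+(n)\leq Z}}\frac1n
\leq U^{-1/(2\log Z)}\prod_{p\leq Z}\big(1-p^{-1+1/\log Z}\big)^{-1}\ll\exp(-L^{1/2}).
\end{equation}

\subsection{Artin coefficients}
Let $\Omega$ and $G$ be as in Theorem~\ref{thm:primes}, and let $\rho$ be an irreducible representation of $G$. We define $\lambda$, $\mu_\rho$ and $\Lambda_\rho$ as the Dirichlet coefficients of $L(s,\rho)$, $1/L(s,\rho)$ and $-L'(s,\rho)/L(s,\rho)$, respectively.

The dimension of $\rho$ is one or two. In the first case, $\lambda$ is a Dirichlet character. In the second, $\rho$ is induced from a finite-order Hecke character $\xi$ of a quadratic field $F$. By the theorems of Hecke and Maass (see \cite[Section~12]{JL}), the $\lambda(n)$ are then the normalized Fourier coefficients of a cusp form. This form is either holomorphic of weight one or a Maass form of eigenvalue $1/4$. In both dimensions,
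\begin{equation}\label{eq:bounds}
|\lambda(n)|\leq\tau(n),\qquad|\mu_\rho(n)|\leq(\dim\rho)^{\omega(n)},\qquad|\Lambda_\rho(n)|\leq2\Lambda(n).
\end{equation}
For a fixed $C>0$, we put
\begin{equation}\label{eq:mustar}
\mu^*(m)=\mu_\rho(m)R_Z(m)\one_{(\dim\rho)^{\omega(m)}\leq L^C}.
\end{equation}

\begin{lemma}\label{lem:mobius}
Let $B,C>0$ be fixed. Let $U\leq M\leq x$, let $I\subseteq[M,2M]$ be an interval, and let $\chi$ be a Dirichlet character of modulus at most $L^B$. Uniformly for $|t|\leq x^3$, we have
\[
\sum_{m\in I}\mu^*(m)\chi(m)m^{it}\ll ML^{-B}.
\]
\end{lemma}

\begin{proof}
If $\dim\rho=1$, then $\mu^*=\mu R_Z\lambda$. The assertion is then \cite[Proposition~2.2]{LWW}, applied to the character $\lambda\chi$.

Suppose that $\dim\rho=2$. Since $\rho\otimes\chi$ is irreducible, the Hecke character $\xi'=\xi\cdot(\chi\circ\Nm_{F/\Q})$ is nontrivial. Its conductor has norm $Q_1\ll L^{2B}$. By Coleman \cite{Coleman}, $L(s,\xi')$ has no zero with
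\[
\Re s\geq1-\frac{c_F}{\log(2Q_1)+(\log T)^{2/3}(\log\log T)^{1/3}},\qquad|\Im s|\leq T,\quad T\geq20,
\]
apart from a possible real zero. By Siegel's theorem over $F$ \cite{Fogels}, that zero is at distance $\gg_\varepsilon Q_1^{-\varepsilon}$ from $1$. Hence, for large $x$, there is no zero with $\Re s\geq1-2L^{-0.7}$ and $|\Im s|\leq3x^3$. The partial fraction expansion then gives $L'(s,\xi')/L(s,\xi')\ll L^2$ for $\Re s\geq1-L^{-0.7}$ and $|\Im s|\leq2x^3$.

We apply Perron's formula to the logarithmic derivative of $L(s-it,\xi')$, truncated at height $\exp(L^{1/10})$, and move the contour to $\Re s=1-L^{-0.7}$. After removing prime powers and using partial summation, we obtain
\begin{equation}\label{eq:primesum}
\sum_{p\leq y}\lambda(p)\chi(p)p^{it}\ll y\exp(-L^{1/20})\qquad(y_0\leq y\leq2x),
\end{equation}
where $y_0=\exp(L^{0.8})$.

There are $O(M\exp(-L^{1/10}))$ integers $m\leq2M$ with $P^+(m)\leq y_0$ or $P^+(m)^2\mid m$. We discard them, as $|\mu^*|\leq L^C$. Every other $m$ has a unique expression $m=kp$ with $p>\max(y_0,P^+(k))$, and then
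\[
\mu^*(m)=-\lambda(p)\mu_\rho(k)R_Z(k)\one_{2^{\omega(k)+1}\leq L^C}.
\]
For fixed $k$, the prime $p$ runs over a subinterval of $(y_0,2M/k]$. By \eqref{eq:primesum}, the total is $\ll ML^{C+1}\exp(-L^{1/20})$.
\end{proof}

\section{The Type II estimate}

Fix $\delta,C>0$. Throughout this section, $M,N\geq x^\delta$ and $MN\asymp x$. The sequences $\alpha$ and $\beta$ are bounded by $L^C$ and are supported on the $Z$-sifted integers in $[M,2M]$ and $[N,2N]$, respectively. We write $\gamma=\alpha*\beta$.

\subsection{The minor arcs}
Fix a real even function $\psi\in C_c^\infty(\R)$ equal to one on $[-4,4]$, and put
\[
S(\theta)=\sum_{a,b,u,v}w(a)w(b)\gamma(u)\overline{\gamma(v)}\,
\psi\Big(\frac{bu-av}Y\Big)e\big(\theta(bu-av-b+a)\big).
\]
For $A_0>0$, let $\mathfrak M\subseteq\R/\mathbb Z$ be the union of the arcs $|\theta-r/q|\leq2L^{A_0}/Y$ with $q\leq L^{A_0}$ and $(r,q)=1$.

\begin{lemma}[{\cite[Sections~3--4]{OpenAI}}]\label{lem:minor}
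For every $A>0$ there are $A_0$ and $J_0$, depending on $\delta,C,A$, such that for every fixed $J\geq J_0$,
\[
\|\gamma\|^2=\frac1{xY}\int_{\mathfrak M}S(\theta)\,d\theta+O(L^{-A}).
\]
\end{lemma}

This is the minor-arc part of the proof of \cite[Theorem~3.1]{OpenAI}. Up to a factor $\asymp_J1$, the quantity $xY\|\gamma\|^2$ is the square $\mathcal Q_Y$ of \cite[Section~3.1]{OpenAI}. That theorem is stated for one particular sequence $\alpha$, but the shape of $\alpha$ is used only for the major term, in \cite[Section~5]{OpenAI}. The operator estimated in Sections~3--4 there does not involve $\alpha$ or $\beta$, which enter only through their supports and the bound $L^C$. The conclusion in the above form, with the order in which the parameters are chosen, is also written out in the proof of \cite[Lemma~4.1]{HLWW}.

\subsection{The major arcs}
We now estimate the major term for the coefficients that we need. As in \cite{MR} and \cite[Section~5]{OpenAI}, we separate the frequencies according to the size of a short Dirichlet polynomial.

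\begin{proposition}\label{prop:typeII}
Let $A$ and $J$ be as in Lemma~\ref{lem:minor}. Suppose that, for every fixed $B>0$,
\begin{equation}\label{eq:SW}
\sum_m\alpha(m)\chi(m)m^{it}\ll_BML^{-B}
\end{equation}
for $|t|\leq x^2$ and all characters $\chi$ of modulus at most $L^B$. Then $\|\gamma\|^2\ll L^{-A}$.
\end{proposition}

\begin{proof}
Put $Q=L^{A_0}$. The set $\mathfrak M$ has measure $O(Q^3/Y)$. It therefore suffices to prove that $S(\theta)\ll xY^2L^{-B}$ on $\mathfrak M$ for every fixed $B$.

Write $\theta=r/q+\nu/Y$ with $q\leq Q$ and $|\nu|\leq2Q$, and put
\[
g(k)=\sum_{bu=k}w(b)e(-\nu b/Y)\gamma(u)e\big(rb(u-1)/q\big),\qquad D(t)=\sum_kg(k)k^{it}.
\]
Then $g$ is supported on $k\asymp xY$, and
\begin{equation}\label{eq:S}
S(\theta)=\sum_{k,k'}g(k)\overline{g(k')}\,\psi\Big(\frac{k-k'}Y\Big)e\Big(\frac{\nu(k-k')}Y\Big).
\end{equation}
Choose a fixed $\psi_0\in C_c^\infty(\R)$ equal to one at $\log(k/(xY))$ for all $k$ in this support. Define
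\[
\Psi(s_1,s_2)=\psi_0(s_1)\psi(y)e(\nu y),\qquad\text{where } y=xe^{s_1}(e^{s_2/x}-1).
\]
The kernel in \eqref{eq:S} equals $\Psi\big(\log(k'/(xY)),\,x\log(k/k')\big)$. The function $\Psi$ is supported in a fixed compact set, and its derivatives of order $j$ are $O_j(Q^j)$. By Fourier inversion,
\[
S(\theta)\ll\iint_{\R^2}\frac{|D(xt_2)D(xt_2-t_1)|}{(1+|t_1|/Q)^6(1+|t_2|/Q)^4}\,dt_1\,dt_2
\ll\frac Qx\int_\R\frac{|D(t)|^2\,dt}{(1+|t|/(xQ))^4}.
\]

The integers $b$ and $u$ are coprime to $q$, so we may expand $e(rb(u-1)/q)$ in products $\chi_1(b)\chi_2(u)$ of characters modulo $q$. Thus $D$ is a combination of at most $Q^2$ products $P_0P_1P_2$, with coefficients bounded by one, where
\[
P_0(t)=\sum_bw(b)e(-\nu b/Y)\chi_1(b)b^{it},
\]
\[
P_1(t)=\sum_m\alpha(m)\chi_2(m)m^{it},\qquad P_2(t)=\sum_n\beta(n)\chi_2(n)n^{it}.
\]
It remains to show that, for every fixed $B$,
\begin{equation}\label{eq:goal}
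\int_\R\frac{|P_0(t)P_1(t)P_2(t)|^2}{(1+|t|/(xQ))^4}\,dt\ll(xY)^2L^{-B}.
\end{equation}
The range $|t|>x^2$ is negligible by trivial bounds. By the mean value theorem for $P_1P_2$, the set on which $|P_0(t)|\leq YL^{-B_1}$ contributes $O((xY)^2QL^{4C+3-2B_1})$. This is acceptable for a sufficiently large fixed $B_1$.

The rest of the integral is $\ll\sum_{t\in\mathcal T}|P_0P_1P_2(t)|^2$ for some $1$-spaced set $\mathcal T\subseteq[-x^2,x^2]$ on which $|P_0|>YL^{-B_1}$. Put $j=\lceil2L/\log Y\rceil\ll L^{0.9}$. An integer is an ordered product of $j$ elements of $\mathcal A$ in at most $(j!)^J$ ways. The coefficients of $P_0^j$ therefore have square sum at most $(j!)^J(4Y)^j$. The discrete mean value theorem \cite[Theorem~9.4]{IK} gives
\[
|\mathcal T|\,(YL^{-B_1})^{2j}\ll L\,(j!)^J(4Y)^{2j}.
\]
Hence $|\mathcal T|\leq\exp(O(L^{0.9}\log L))=x^{o(1)}$.

Van der Corput's estimates \cite[Chapter~8]{IK} give
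\[
\sum_{N\leq n\leq2N}n^{it}\ll\frac N{1+|t|}+N^{1-\delta'}\qquad(|t|\leq2x^2),
\]
where $\delta'>0$ depends only on $\delta$. By the Hal\'asz--Montgomery inequality,
\[
\sum_{t\in\mathcal T}|P_2(t)|^2\leq\sum_n|\beta(n)|^2\,\max_{t\in\mathcal T}\sum_{t'\in\mathcal T}\Big|\sum_{N\leq n\leq2N}n^{i(t-t')}\Big|\ll N^2L^{2C+1}.
\]
We bound $P_0$ trivially and $P_1$ by \eqref{eq:SW} with a sufficiently large exponent. This proves \eqref{eq:goal}.
\end{proof}

\section{Two Type I estimates}

In this section, $\Phi\in C_c^\infty((0,\infty))$ is a fixed real function, and $\kappa$ is a sequence with
\begin{equation}\label{eq:kappa}
|\kappa(d)|\leq2L\tau(d),\qquad\kappa(d)=0\quad(d>U^3).
\end{equation}
Both estimates hold for every fixed $J$.

\subsection{Representations of dimension two}
We use the following case of \cite[Theorem~1]{Harcos}. Let $\lambda_1,\lambda_2$ be the normalized Fourier coefficients of two fixed holomorphic or Maass cusp forms, of any level and nebentypus. For positive integers $k_1,k_2,k$ with $(k_1,k_2)=1$, and for $X_1,X_2\geq1$,
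\begin{equation}\label{eq:harcos}
\sum_{k_1m_1-k_2m_2=k}\lambda_1(m_1)\lambda_2(m_2)\Phi\Big(\frac{k_1m_1}{X_1}\Big)\Phi\Big(\frac{k_2m_2}{X_2}\Big)
\ll_\varepsilon(X_1+X_2)^{1/10}(X_1X_2)^{2/5+\varepsilon}.
\end{equation}

\begin{proposition}\label{prop:cusp}
Let $\dim\rho=2$ and $f(n)=\Phi(n/x)(\kappa*\lambda)(n)$. Then $\|f\|\ll L^{-A}$ for every fixed $A>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:trivial}(ii) and symmetry, we need only consider coprime $a<b$ in the support of $w$. The map $h\mapsto(ah+1,bh+1)$ is a bijection from the positive integers onto the solutions of $bu-av=b-a$ with $u,v>1$. Therefore
\[
\sum_hf(ah+1)\overline{f(bh+1)}
=\sum_{d,d'}\kappa(d)\overline{\kappa(d')}
\sum_{bdm-ad'm'=b-a}\lambda(m)\overline{\lambda(m')}\,\Phi\Big(\frac{dm}x\Big)\Phi\Big(\frac{d'm'}x\Big).
\]
Put $g=(bd,ad')$. The inner sum is empty unless $g\mid b-a$. In that case we apply \eqref{eq:harcos} to the forms attached to $\rho$ and $\bar\rho$, with
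\[
k_1=\frac{bd}g,\quad k_2=\frac{ad'}g,\quad k=\frac{b-a}g,\quad X_1=\frac{bx}g,\quad X_2=\frac{ax}g.
\]
Since $1\leq X_1,X_2\leq4xY=x^{1+o(1)}$, the inner sum is $O(x^{0.91})$. Also $\sum_d|\kappa(d)|\ll x^{0.03}L^2$. Each pair $(a,b)$ thus contributes $O(x^{0.98})$, and the total contribution to $\|f\|^2$ is $O(Yx^{-0.02})$.
\end{proof}

\subsection{Representations of dimension one}
For a Dirichlet character there is a main term. We show that the divisor sum may be replaced by its mean.

\begin{proposition}\label{prop:char}
Let $\chi$ be a fixed Dirichlet character, and suppose that $\kappa$ is supported on $z$-sifted integers. Put
\[
f(n)=\Phi(n/x)\chi(n)R_z(n)\sum_d\kappa(d)\Big(\one_{d\mid n}-\frac1d\Big).
\]
Then $\|f\|\ll L^{-A}$ for every fixed $A>0$.
\end{proposition}

\begin{proof}
We again use Lemma~\ref{lem:trivial}(ii), and fix coprime $a,b$ in the support of $w$. Put $f_0(n)=\Phi(n/x)\chi(n)R_z(n)$ and $H(h)=f_0(ah+1)\overline{f_0(bh+1)}$. The function $H$ is bounded and supported on $h\ll x/Y$.

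For every $z$-sifted $k\leq U^6$ and every class $h_0$ modulo $k$, we have
\begin{equation}\label{eq:fund}
\sum_{h\equiv h_0\,(\mathrm{mod}\,k)}H(h)=\frac1k\Big\{\mathfrak m+O\Big(\frac xY\exp(-L^{1/2})\Big)\Big\},
\end{equation}
where $\mathfrak m$ is independent of $k$ and $h_0$. To see this, split $h$ into classes to the modulus of $\chi$. Each remaining prime up to $z$ excludes at most two classes of $h$, and the prime $2$ excludes only one, as $a$ and $b$ are odd. All these moduli are coprime to $k$. The fundamental lemma of the sieve \cite[Lemma~6.3]{IK}, with level $x^{1/10}$, and partial summation give \eqref{eq:fund}.

For $d,d'$ in the support of $\kappa$, put
\[
\Sigma(d,d')=\sum_hH(h)\Big(\one_{d\mid ah+1}-\frac1d\Big)\Big(\one_{d'\mid bh+1}-\frac1{d'}\Big).
\]
Suppose first that $(d,d')=(dd',ab)=1$. We apply \eqref{eq:fund} with $k=dd',d,d',1$. The four main terms cancel, and
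\[
\Sigma(d,d')\ll\frac{x}{Ydd'}\exp(-L^{1/2}).
\]
In general, the condition $d\mid ah+1$ defines at most one class modulo $d$, and similarly for $d'$. The two conditions can hold together only if $(d,d')\mid b-a$. Hence
\[
\Sigma(d,d')\ll\frac xY\Big(\frac1{dd'}+\frac{\one_{(d,d')\mid b-a}}{[d,d']}\Big).
\]
We sum this bound against $|\kappa(d)\kappa(d')|$ over the remaining pairs. The pairs for which $dd'$ is divisible by a given prime $p\mid ab(b-a)$ contribute $\ll(x/Y)L^{O(1)}/p$. There are $O(L)$ such primes, and only those exceeding $z$ occur. Every other remaining pair has a common prime factor $p>z$ with $p\nmid b-a$. For a given $p$, these pairs contribute $\ll(x/Y)L^{O(1)}/p^2$. Altogether,
\[
\sum_hf(ah+1)\overline{f(bh+1)}\ll\frac{xL^{O(1)}}{Yz}.
\]
Summation over $a$ and $b$ completes the proof.
\end{proof}

\section{Primes with a prescribed Frobenius class}\label{sec:primes}

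\subsection{Comparison with a sifted model}
We put $D_\rho=\lambda R_z/V(z)$ if $\dim\rho=1$, and $D_\rho=0$ if $\dim\rho=2$.

\begin{proposition}\label{prop:compare}
Fix $A>0$ and a real $\Phi\in C_c^\infty((0,\infty))$. If $J$ is sufficiently large, then
\[
\big\|\Phi(\cdot/x)(\Lambda_\rho-D_\rho)\big\|\ll L^{-A}.
\]
\end{proposition}

\begin{proof}
Following \cite[Proposition~2.1]{LWW}, we use Vaughan's identity on the $Z$-sifted integers. Write $\lambda^\flat,\mu^\flat,\Lambda^\flat$ for the products of $\lambda,\mu_\rho,\Lambda_\rho$ with $R_Z$. The subscripts $\leq$ and $>$ denote restriction to $n\leq U$ and to $n>U$. On $n\asymp x$, the functions $\Lambda_\rho$ and $\Lambda^\flat$ differ only at proper prime powers, which are negligible by Lemma~\ref{lem:trivial}(i). For $n>U$, we have
\begin{equation}\label{eq:vaughan}
\Lambda^\flat=\mu^\flat_\leq*(\lambda^\flat\log)-\mu^\flat_\leq*\Lambda^\flat_\leq*\lambda^\flat+\mu^\flat_>*\Lambda^\flat_>*\lambda^\flat.
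\end{equation}

We begin with the last term. By \eqref{eq:bounds}, the sequence $\beta=\Lambda^\flat_>*\lambda^\flat$ satisfies $|\beta(n)|\leq\tau(n)\log n$. We replace $\mu^\flat$ by the function $\mu^*$ of \eqref{eq:mustar}, and we delete the terms with $|\beta(n)|>L^{C+2}$. On $n\asymp x$, this changes the convolution only where $\tau(n)>L^C$, and there are $O(xL^{1-C})$ such integers. By Lemma~\ref{lem:trivial}(i), the error is $O(L^{-A})$ once $C$ is large in terms of $A$. This choice of $C$ does not depend on $J$.

We split the two variables into $O(L)$ pairs of dyadic intervals, with $M,N\geq U$ and $MN\asymp x$. We separate them in $\Phi(mn/x)$ by Mellin inversion. The frequencies $|v|>x$ are negligible. For $|v|\leq x$, the sequence $\mu^*(m)m^{iv}$ on $(M,2M]$ satisfies \eqref{eq:SW} by Lemma~\ref{lem:mobius}. We apply Proposition~\ref{prop:typeII} with $\delta=1/100$, coefficient bound $L^{C+2}$ and accuracy $2A+2$. This determines $J$. By Minkowski's inequality, the last term of \eqref{eq:vaughan} contributes $O(L^{-A})$.

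We turn to the first two terms. Put $y=z$ if $\dim\rho=1$, and $y=1$ if $\dim\rho=2$. Let $\nu$ be the restriction of $\mu_\rho$ to the integers whose prime factors all lie in $(y,Z]$. A comparison of Euler products gives $\lambda^\flat=\nu*(\lambda R_y)$. By \eqref{eq:rankin} and Lemma~\ref{lem:trivial}(i), we may replace $\nu$ by $\nu_\leq$. The first two terms then become
\begin{equation}\label{eq:typeI}
\log(n/x)\,(\kappa_1*\lambda R_y)(n)+(\kappa_2*\lambda R_y)(n),
\end{equation}
where
\[
\kappa_1=\mu^\flat_\leq*\nu_\leq,\qquad
\kappa_2=\big(\mu^\flat_\leq\log(x/\cdot)-\mu^\flat_\leq*\Lambda^\flat_\leq\big)*\nu_\leq.
\]
Both sequences satisfy \eqref{eq:kappa}, because $\mu^\flat$ and $\nu$ are supported on coprime integers and $2\Lambda*\tau=\tau\log$. If $\dim\rho=2$, we finish by applying Proposition~\ref{prop:cusp} to $\Phi(t)\log t$ and to $\Phi(t)$.

Suppose that $\dim\rho=1$. Then $\kappa_i=\lambda\tilde\kappa_i$, where $\tilde\kappa_i$ is the sequence attached to the trivial representation. Since $\tilde\kappa_i$ is supported on $z$-sifted integers,
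\[
(\kappa_i*\lambda R_z)(n)=\lambda(n)R_z(n)\sum_{d\mid n}\tilde\kappa_i(d).
\]
By Proposition~\ref{prop:char}, we may replace the last sum by $\sum_d\tilde\kappa_i(d)/d$. To evaluate this mean, we write $\mu R_Z=\mu*\one_{P^+\leq Z}$. We use \eqref{eq:rankin} when the second variable exceeds $U^{1/2}$, and the prime number theorem otherwise. For every fixed $B$, this gives
\[
\sum_{d\leq U}\frac{\mu(d)R_Z(d)}d\ll L^{-B},\qquad
\sum_{d\leq U}\frac{\mu(d)R_Z(d)}d\log\frac xd=\frac1{V(Z)}+O(L^{-B}).
\]
For the trivial representation, \eqref{eq:rankin} also gives $\sum_{d\leq U}\nu(d)/d=V(Z)/V(z)+O(L^{-B})$. Consequently, for every fixed $B$,
\[
\sum_d\frac{\tilde\kappa_1(d)}d\ll L^{-B},\qquad\sum_d\frac{\tilde\kappa_2(d)}d=\frac1{V(z)}+O(L^{-B}).
\]
Thus \eqref{eq:typeI} may be replaced by $D_\rho(n)$.
\end{proof}

\subsection{A lower bound for the model}
The model is sifted only up to $z=Y^{o(1)}$, so it can be bounded below for each individual modulus.

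\begin{lemma}\label{lem:model}
Fix an even integer $q_0\geq2$ and an integer $r$ coprime to $q_0$, and put $g=(r-1,q_0)$. Uniformly for positive integers $q$ coprime to $q_0$,
\[
\sum_{agq+1\equiv r\,(\mathrm{mod}\,q_0)}w(a)R_z(agq+1)\gg V(z)YL^{-1/5}.
\]
\end{lemma}

\begin{proof}
Write $a=a'p$ with $p\in\mathcal P_J$. We fix $a'$ and put $T=Y/a'$. By \eqref{eq:Y}, we have $\log T\sim\frac32L^{\vartheta_J}$. Hence every prime $p\in(2T,3T]$ lies in $\mathcal P_J$ and satisfies $w(a'p)\geq1/2$.

The congruence in the sum is equivalent to $a'qp\equiv(r-1)/g\pmod{q_0/g}$. It places $p$ in one reduced class, and it makes $agq+1$ coprime to $q_0$. A prime $\ell\leq z$ with $\ell\nmid q_0$ excludes one reduced class of $p$ modulo $\ell$ if $\ell\nmid q$, and none otherwise. We apply the fundamental lemma with level $T^{1/4}$, together with the Bombieri--Vinogradov theorem. The number of remaining primes in $(2T,3T]$ is
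\[
\gg\frac T{\log T}\prod_{2<\ell\leq z}\Big(1-\frac1{\ell-1}\Big)\gg\frac{V(z)Y}{a'L^{1/5}}.
\]
Since $\sum1/a'=(\log2)^{J-1}+o(1)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
By dyadic summation, it suffices to consider $X<q\leq2X$. Let $\Omega^{\mathrm{ab}}$ be the maximal abelian subfield of $\Omega$, and let $q_0$ be twice its conductor. Every $q$ under consideration is coprime to $q_0$. Choose a reduced class $r$ modulo $q_0$ whose Artin symbol on $\Omega^{\mathrm{ab}}$ is the restriction of $\sigma$, and put $g=(r-1,q_0)$.

Fix $\Phi$ equal to one on $[1/2,9q_0]$, and choose $J$ by Proposition~\ref{prop:compare}. We then choose $x$ so that $x\exp(-\frac32L^{\vartheta_J})=X$. By \eqref{eq:Y}, we have $x/2<XY\leq x$. For $X<q\leq2X$ and $w(a)\neq0$, it follows for large $X$ that
\[
\Phi\big((agq+1)/x\big)=1,\qquad agq+1\leq q\exp\big((\log q)^{1/5}\big).
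\]

Summing over the irreducible representations of $G$, we put
\[
\Lambda_\sigma(n)=\one_{n\text{ prime}}\sum_\rho\overline{\tr\rho(\sigma)}\,\Lambda_\rho(n),\qquad
D_\sigma(n)=\sum_\rho\overline{\tr\rho(\sigma)}\,D_\rho(n).
\]
By orthogonality in $G$, the value of $\Lambda_\sigma$ at an unramified prime is zero unless its Frobenius class contains $\sigma$. By orthogonality in $\Gal(\Omega^{\mathrm{ab}}/\Q)$, we have $D_\sigma\geq0$, and $D_\sigma(n)\geq R_z(n)/V(z)$ when $n\equiv r\pmod{q_0}$. Proposition~\ref{prop:compare} and Lemma~\ref{lem:trivial}(i) give
\[
\|\Phi(\cdot/x)(D_\sigma-\Lambda_\sigma)\|\ll L^{-A}.
\]
If $q$ has no prime $\ell$ of the required kind, then Lemma~\ref{lem:model} yields
\[
\sum_aw(a)(D_\sigma-\Lambda_\sigma)(agq+1)\gg YL^{-1/5}.
\]
We retain only the terms $h=gq$ in \eqref{eq:norm}. The number of such $q$ is therefore
\[
\ll\frac{xYL^{-2A}}{Y^2L^{-2/5}}\ll XL^{2/5-2A}.
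\]
Since $L\sim\log X$ and $A$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of the main theorem}

We may assume that $c_1,c_2,c_3\in\mathcal O_K$. The next two lemmas hold for every totally real field $K$. They adapt the criterion that Kraus \cite{Kraus} used over $\Q(\sqrt5)$, and the counting argument of \cite{AHB}.

\subsection{The Frey curve}
We need the following three facts about elliptic curves $E/K$. In (b) and (c), the prime $p$ is sufficiently large in terms of $K$.
\begin{enumerate}
\item[(a)] Only finitely many $j$-invariants in $K$ belong to non-modular curves (Freitas--Le Hung--Siksek \cite{FLS}; see \cite[Theorem~5]{FS}).
\item[(b)] If $E$ is semistable at all primes above $p$, then $\bar\rho_{E,p}$ is irreducible (\cite[Theorem~6]{FS}, applied over the Galois closure of $K$).
\item[(c)] Let $\Delta_{\mathfrak q}$ be the minimal discriminant at $\mathfrak q$. Suppose that $E$ is modular, that $\bar\rho_{E,p}$ is irreducible, and that at every $\mathfrak q\mid p$ the curve is semistable with $p\mid v_{\mathfrak q}(\Delta_{\mathfrak q})$. Then $\bar\rho_{E,p}\simeq\bar\rho_{\mathfrak f,\varpi}$ for a Hilbert newform $\mathfrak f$ of parallel weight two and a prime $\varpi\mid p$ of its coefficient field. The level of $\mathfrak f$ is the conductor of $E$, divided by those primes $\mathfrak q$ of multiplicative reduction for which $p\mid v_{\mathfrak q}(\Delta_{\mathfrak q})$ (Fujiwara, Jarvis and Rajaei; see \cite[Theorem~7]{FS}).
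\end{enumerate}

\begin{lemma}\label{lem:frey}
Let $p$ be sufficiently large in terms of $K,c_1,c_2,c_3$, and let $(x_1,x_2,x_3)$ satisfy \eqref{eq:fermat}. Let $\mathfrak l$ be an ideal of $\mathcal O_K$ of prime norm $\ell$, where
\[
\ell\equiv1\pmod p,\qquad\ell\equiv3\pmod4,\qquad\ell<p^2/9.
\]
Then $x_1/x_3$ and $x_2/x_3$ are units at $\mathfrak l$.
\end{lemma}

\begin{proof}
Fix integral ideals representing the ideal classes of $K$. After scaling, the $x_i$ are integral and generate one of these ideals. Let $S$ be the set of primes dividing $2c_1c_2c_3$ or one of the representatives. Consider the curve
\[
E:\quad\mathsf y^2=\mathsf x(\mathsf x-c_1x_1^p)(\mathsf x+c_2x_2^p),
\]
of discriminant $16(c_1c_2c_3)^2(x_1x_2x_3)^{2p}$. A prime $\mathfrak q\notin S$ divides at most one of the $x_i$. The model is therefore minimal at $\mathfrak q$, and $p\mid v_{\mathfrak q}(\Delta_{\mathfrak q})$. The reduction is multiplicative if $\mathfrak q\mid x_1x_2x_3$, and good otherwise.

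We first check modularity. Put $t=-c_1x_1^p/(c_3x_3^p)$, so that $j(E)=256(t^2-t+1)^3t^{-2}(1-t)^{-2}$. By (a), only finitely many values of $t$ give a non-modular curve. Suppose that one value of $t$ occurs for infinitely many $p$. Then $-c_3t/c_1$ and $-c_3(1-t)/c_2$ are $p$th powers in $K^\times$ for infinitely many $p$. They are thus roots of unity, and so equal $\pm1$. This contradicts $c_1\pm c_2\pm c_3\neq0$. Hence $E$ is modular for large $p$.

By (b) and (c), we obtain a newform $\mathfrak f$ whose level is supported on $S$. Conductor exponents of elliptic curves over $K$ are bounded, so $\mathfrak f$ lies in a finite set independent of $p$ and of the solution. For $\mathfrak q\notin S$ with $\mathfrak q\nmid p$, a comparison of traces gives
\begin{equation}\label{eq:traces}
a_{\mathfrak q}(\mathfrak f)\equiv
\begin{cases}a_{\mathfrak q}(E)\pmod\varpi,&\mathfrak q\nmid x_1x_2x_3,\\
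\pm(\Nm\mathfrak q+1)\pmod\varpi,&\mathfrak q\mid x_1x_2x_3.\end{cases}
\end{equation}
In the first case, $a_{\mathfrak q}(E)\equiv\Nm\mathfrak q+1\pmod4$, because $E$ has full rational $2$-torsion.

As $p$ is large, we may assume that $\mathfrak f$ arises in this way for infinitely many exponents. For a fixed $\mathfrak q\notin S$, the right side of \eqref{eq:traces} takes finitely many values. One of them is then congruent to $a_{\mathfrak q}(\mathfrak f)$ modulo infinitely many primes, and hence equal to it. The values $\pm(\Nm\mathfrak q+1)$ are excluded by the bound $|a_{\mathfrak q}(\mathfrak f)|\leq2(\Nm\mathfrak q)^{1/2}$ of \cite{Blasius}. It follows that, for every $\mathfrak q\notin S$,
\begin{equation}\label{eq:mod4}
a_{\mathfrak q}(\mathfrak f)\in\mathbb Z,\qquad a_{\mathfrak q}(\mathfrak f)\equiv\Nm\mathfrak q+1\pmod4.
\end{equation}

Since $\ell>p$, we have $\mathfrak l\notin S$ and $\mathfrak l\nmid p$. Suppose that $\mathfrak l\mid x_1x_2x_3$. Then \eqref{eq:traces} gives $a_{\mathfrak l}(\mathfrak f)\equiv\pm2\pmod p$. Since $|a_{\mathfrak l}(\mathfrak f)|\leq2\sqrt\ell<p-2$, we obtain $a_{\mathfrak l}(\mathfrak f)=\pm2$. But \eqref{eq:mod4} shows that $4\mid a_{\mathfrak l}(\mathfrak f)$. This contradiction proves the lemma.
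\end{proof}

\subsection{The resultant}
For $n\geq1$, we put
\[
W_n=\prod_{\zeta^n=1}\ \prod_{\zeta'^n=1}(c_1\zeta+c_2\zeta'+c_3)\in\mathcal O_K.
\]

\begin{lemma}\label{lem:wendt}
There is an integer $m\geq3$ with the following property. If $m\nmid n$, then $W_n\neq0$, and $\Nm_{K/\Q}W_n$ has $O(n^2)$ distinct prime factors.
\end{lemma}

\begin{proof}
We regard $K$ as a subfield of $\R$. Suppose that $c_1\zeta+c_2\zeta'+c_3=0$ for roots of unity $\zeta,\zeta'$. The equation $|c_1\zeta+c_3|=|c_2|$ determines $\Re\zeta$, and hence the order of $\zeta$. If $\zeta=\pm1$, then $\zeta'$ is real, contrary to $c_1\pm c_2\pm c_3\neq0$. We take $m$ to be the order of $\zeta$ if such a relation exists, and $m=3$ otherwise. The last assertion follows from $\log|\Nm_{K/\Q}W_n|\ll n^2$.
\end{proof}

\subsection{The Frobenius class and completion of the proof}
We write $\zeta_k=e(1/k)$ and use $\iota$ for complex conjugation.

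\begin{lemma}\label{lem:class}
Let $K$ be as in Theorem~\ref{thm:main}, and let $m\geq3$. There are $\Omega$ and $\sigma$ as in Theorem~\ref{thm:primes} with the following property. Every sufficiently large prime $\ell$ whose Frobenius class contains $\sigma$ is the norm of an ideal of $\mathcal O_K$, and satisfies
\[
\ell\equiv3\pmod4,\qquad\ell\not\equiv1\pmod m.
\]
\end{lemma}

\begin{proof}
In each case $\Omega$ will contain $\zeta_{4m}$. The congruences then amount to $\sigma(\zeta_4)\neq\zeta_4$ and $\sigma(\zeta_m)\neq\zeta_m$. An unramified prime is the norm of an ideal of $\mathcal O_K$ precisely when its Frobenius element fixes one of the embeddings of $K$.

Suppose first that $K$ lies in an abelian extension of a quadratic field $F$. Let $\Omega$ be generated by $F$, the conjugates of $K$ and $\zeta_{4m}$. This field is Galois over $\Q$ and abelian over $F$. Since $K$ is totally real, we may take $\sigma=\iota$. This covers (ii), and with it all fields of degree at most three and all quartic fields with a quadratic subfield.

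A remaining quartic field has group $A_4$ or $S_4$. Let $\Omega_0$ be the splitting field of its cubic resolvent. It is totally real, with group $C_3$ or $S_3$, so $\Omega=\Omega_0(\zeta_{4m})$ is abelian over a field of degree at most two. Choose $\sigma_0\in\Gal(\Omega/\Q)$ of order a power of $3$ that acts nontrivially on $\Omega_0$, and put $\sigma=\iota\sigma_0$. An odd power of $\sigma$ inverts $\zeta_{4m}$, which gives the two congruences. Moreover, $\sigma$ has order three on $\Omega_0$. Every corresponding Frobenius element in $S_4$ is therefore a $3$-cycle, and has a fixed point.

Finally, suppose that (iii) holds, with prime degree $k$. By a theorem of Galois, the group of the Galois closure acts on the embeddings of $K$ as a group $C_k\rtimes C_d$ of affine maps of $\mathbb F_k$. If $d\leq2$, we are in case (ii). Otherwise, let $\Omega_0$ be the cyclic field of degree $d$ fixed by $C_k$, and put $\Omega=\Omega_0(\zeta_{4m})$. Consider the automorphisms of $\Omega$ that move $\zeta_4$. Since $\Omega_0$ is real, a proportion $1/d\leq1/3$ of them act trivially on $\Omega_0$. Those fixing $\zeta_m$, if there are any, form a coset that omits $\iota$, so their proportion is at most $1/2$. We choose $\sigma$ outside these two sets. Every corresponding Frobenius element is an affine map with multiplier different from $1$, and has a fixed point.
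\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $m$ from Lemma~\ref{lem:wendt}, and $\Omega,\sigma$ from Lemma~\ref{lem:class}. Put $n_0=\exp((\log X)^{1/5})$. By Theorem~\ref{thm:primes}, all but $O(X(\log X)^{-A})$ primes $p\leq X$ have a prime $\ell=np+1$ such that
\[
n\leq n_0,\qquad m\nmid n,\qquad\ell\equiv3\pmod4,\qquad\ell<p^2/9,
\]
and $\ell=\Nm\mathfrak l$ for an ideal $\mathfrak l$ of $\mathcal O_K$.

Suppose that such a $p$ is large and that \eqref{eq:fermat} has a solution. By Lemma~\ref{lem:frey}, the elements $(x_1/x_3)^p$ and $(x_2/x_3)^p$ reduce to $n$th roots of unity in $\mathcal O_K/\mathfrak l=\mathbb F_\ell$. Choose a prime of $K(\zeta_n)$ above $\mathfrak l$. Since $\ell\nmid n$, these two residues are the reductions of complex $n$th roots of unity $\zeta$ and $\zeta'$. The chosen prime then divides $c_1\zeta+c_2\zeta'+c_3$. Hence $\ell\mid\Nm_{K/\Q}W_n$.

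The pair $(n,\ell)$ determines $p$. By Lemma~\ref{lem:wendt}, the number of these primes $p$ is
\[
\ll\sum_{n\leq n_0}n^2\leq\exp\big(3(\log X)^{1/5}\big).
\]
This is $O(X(\log X)^{-A})$, and the theorem follows.
\end{proof}

\begin{remark}
Conditions (i)--(iii) are used only in Lemma~\ref{lem:class}. If Theorem~\ref{thm:primes} held for every Galois extension, the choice $\sigma=\iota$ would give Theorem~\ref{thm:main} for every totally real field. We have no analogue of Proposition~\ref{prop:cusp} in dimension three or more. The fields of least degree left open are the quintic fields with group $A_5$ or $S_5$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AHB} L. M. Adleman and D. R. Heath-Brown, \emph{The first case of Fermat's last theorem}, Invent. Math. \textbf{79} (1985), 409--416.

\bibitem{RQ} \emph{Asymptotic Fermat over almost all real quadratic fields}, preprint, arXiv:2612.28053, 2026.

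\bibitem{Blasius} D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, Noncommutative geometry and number theory, Aspects Math. E37, Vieweg, 2006, 35--56.

\bibitem{CES} I. Chen, A. Efemwonkieke and D. Sun, \emph{Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$}, arXiv:2203.07870.

\bibitem{Coleman} M. D. Coleman, \emph{A zero-free region for the Hecke $L$-functions}, Mathematika \textbf{37} (1990), 287--304.

\bibitem{Deconinck} H. Deconinck, \emph{On the generalized Fermat equation over totally real fields}, Acta Arith. \textbf{173} (2016), 225--237.

\bibitem{Fogels} E. Fogels, \emph{\"Uber die Ausnahmenullstelle der Heckeschen $L$-Funktionen}, Acta Arith. \textbf{8} (1963), 307--309.

\bibitem{Fouvry} \'E. Fouvry, \emph{Th\'eor\`eme de Brun--Titchmarsh; application au th\'eor\`eme de Fermat}, Invent. Math. \textbf{79} (1985), 383--407.

\bibitem{FKS} N. Freitas, A. Kraus and S. Siksek, \emph{Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem}, Adv. Math. \textbf{363} (2020), 106964.

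\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015), 159--206.

\bibitem{FS} N. Freitas and S. Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. \textbf{151} (2015), 1395--1415.

\bibitem{HK} E. Halberstadt and A. Kraus, \emph{Courbes de Fermat: r\'esultats et probl\`emes}, J. reine angew. Math. \textbf{548} (2002), 167--234.

\bibitem{Harcos} G. Harcos, \emph{An additive problem in the Fourier coefficients of cusp forms}, Math. Ann. \textbf{326} (2003), 347--365.

\bibitem{HLWW} G. Hu, G. L\"u, Z. Wang and J. Wu, \emph{On the higher-order Titchmarsh divisor problem}, arXiv preprint, November 2026.

\bibitem{Hughes} S. D. Hughes, \emph{Two-point Chowla and multiplicative functions at shifted primes}, arXiv:2612.15815, 2026.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, American Mathematical Society, 2004.

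\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\mathrm{GL}(2)$}, Lecture Notes in Math. 114, Springer, 1970.

\bibitem{JM} F. Jarvis and P. Meekin, \emph{The Fermat equation over $\Q(\sqrt2)$}, J. Number Theory \textbf{109} (2004), 182--196.

\bibitem{Kraus} A. Kraus, \emph{Sur le th\'eor\`eme de Fermat sur $\Q(\sqrt5)$}, Ann. Math. Qu\'ebec \textbf{39} (2015), 49--59.

\bibitem{Kraus2} A. Kraus, \emph{Le th\'eor\`eme de Fermat sur certains corps de nombres totalement r\'eels}, arXiv:1709.08356.

\bibitem{LWW} G. L\"u, Z. Wang and J. Wu, \emph{On the Hardy--Littlewood--Chowla conjecture}, arXiv:2610.20242, 2026.

\bibitem{MR} K. Matom\"aki and M. Radziwi{\l}{\l}, \emph{Multiplicative functions in short intervals}, Ann. of Math. (2) \textbf{183} (2016), 1015--1056.

\bibitem{OpenAI} OpenAI, \emph{The Poisson--Dirichlet law for prime predecessors}, preprint, 24 September 2026, \url{https://github.com/openai/math}.

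\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. reine angew. Math. \textbf{313} (1980), 161--170.

\bibitem{Wendt} E. Wendt, \emph{Arithmetische Studien \"uber den letzten Fermatschen Satz}, J. reine angew. Math. \textbf{113} (1894), 335--347.

\bibitem{Wiles} A. Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. (2) \textbf{141} (1995), 443--551.

\end{thebibliography}
\end{document}
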